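\documentclass[aps,pra,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\hH}{\hat H}
\newcommand{\avg}{\operatorname*{avg}}
\begin{document}
\title{Bose-Einstein Condensation in a Trap: Proof of a Shell-Shaped Condensate in a Dense Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Bose-Einstein condensation in the exact ground state of trapped hard-core lattice bosons, at any filling and in any dimension $d\ge2$. The hopping has a large but fixed range, while the trap and the particle number grow without bound. There is a single condensate. Up to an error that vanishes for large range, its density is $\rho(1-\rho)$, where $\rho$ is the local total density. In a dense cloud it is therefore expelled from the center and forms a phase-coherent shell, as predicted by Ziegler and Shukla. The proof uses stable polynomials and requires neither reflection positivity nor translation invariance.
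\end{abstract}
\maketitle

\section{Introduction}

In a dilute trapped gas the condensate is largest where the cloud is densest. This must change when the hard cores of the atoms fill much of the available space. Ziegler and Shukla \cite{ZS} studied this regime with a slave boson representation of a lattice gas. They predicted that the condensate is largest where the lattice is half filled, that it is depleted in a denser center, and that the momentum distribution narrows as a result. Their calculation drops quantum fluctuations and then uses a saddle point and the Thomas-Fermi approximation. Superfluid shells were later studied by further approximations and by simulation \cite{shell}.

A saddle point presupposes that the whole cloud has one phase. That assumption can fail: in one dimension the trapped hard-core gas has no condensate \cite{RM}. Proofs of condensation are available in other regimes. They cover the trapped gas in the Gross-Pitaevskii limit \cite{LS} and, recently, the homogeneous dilute hard-sphere gas in the thermodynamic limit \cite{OA1}. For dense hard-core gases they cover the complete graph \cite{TP}, which has no spatial structure, and half-filled lattices \cite{DLS}, also with a weak staggered potential \cite{ALSSY}. The latter proofs use reflection positivity, which a trap destroys. We know of no proof of condensation for a dense hard-core gas in a trap.

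Here we give such a proof and determine the condensate wave function. The hopping is of Kac type \cite{KUH}, for instance proportional to $e^{-|x-y|/R}$ in three dimensions. The range $R$ is large, but it does not grow with the trap. Phase fluctuations must therefore be controlled on arbitrarily many length scales.

The argument has two parts. In Sect.~II we state the result and show that mean-field theory is correct at distances of order $R$. In Sect.~III we prove coherence across the trap. That part uses the Lee-Yang property of the hopping \cite{SF,Wei}. The idea of combining this property with pins that are later removed comes from the recent treatment of the Heisenberg ferromagnet \cite{OA2}. Our pins and estimates differ from those used there, which rest on the loop representation of the isotropic magnet. Positive temperature and strictly nearest-neighbor hopping are not covered.

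\section{Trapped Hard-Core Bose Gas}

Let $U\subset\mathbb R^d$, $d\ge2$, be a closed cube, let $V$ be continuous on $U$, and put $\Lambda=LU\cap\mathbb Z^d$. A state $\xi$ is a function of the set $T\subset\Lambda$ of occupied sites. We have $(b_x\xi)(T)=\xi(T+x)$ for $x\notin T$, and zero otherwise. With $n_x=b_x^\dagger b_x$, the Hamiltonian is
\begin{equation}
H=-\sum_{x\ne y}t_{xy}b_x^\dagger b_y+\sum_xV(x/L)n_x,\qquad t_{xy}=R^{-d}J\Big(\frac{x-y}R\Big).
\end{equation}
Here $R$ is an integer and $J$ is a continuous nonincreasing function of $|x|$ with
\begin{equation}
\int J=1,\qquad J(x)\ge c\,e^{-|x|^\alpha}\quad\text{for some } c>0,\ 0<\alpha<d-1.
\label{J}
\end{equation}
An example in $d=3$ is $J=e^{-|x|}/8\pi$. Let $N/L^d\to\mathcal N\in(0,|U|)$. The normalized $N$-particle ground state $\psi$ is unique and positive, and its one-particle density matrix is $\gamma(x,y)=\langle\psi,b_x^\dagger b_y\psi\rangle$.

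We write $b(f)=\sum f_xb_x$ and $n(f)=\sum f_xn_x$, so that $\|b(f)\|\le|f|_1$. From now on a \emph{cube} is a set $\ell(z+[0,1)^d)\cap\mathbb Z^d$ with $z\in\mathbb Z^d$, \emph{side} $\ell=kR$ and \emph{size} $k\in\{1,2,4,\dots\}$. Cubes of size one are \emph{cells}. For a cube $Q$ we put $g_Q=1_Q/|Q|$. The constants $c,C>0$ never depend on $R$ or $L$. The notation $X\approx Y$ means
\[
\lim_{R\to\infty}\limsup_{L\to\infty}|X-Y|=0 .
\]

\subsection{Mean-Field Theory}

A product state with amplitude $\eta$ and density $\varrho$ has, at chemical potential $u$, the formal energy
\begin{equation}
\mathcal E_u=-\iint J(x-y)\bar\eta(x)\eta(y)-u\int\varrho,\qquad|\eta|^2\le\varrho(1-\varrho).
\label{MF}
\end{equation}
The best constant fields are well known \cite{MM}. They are $\varrho=\rho(u)$ and $|\eta|=m(u)$, where
\begin{equation}
\rho(u)=\tfrac12[(u+1)_+-(u-1)_+],\qquad m(u)^2=\rho(1-\rho)=\tfrac14(1-u^2)_+ .
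\end{equation}
Define $\mu$ by $\int_U\rho(\mu-V)=\mathcal N$. The integral is strictly increasing in $\mu$ as long as its value lies in $(0,|U|)$. The Thomas-Fermi order parameter and its shell are
\[
\Phi(x)=m(\mu-V(x)),\qquad\mathcal S=\{x\in\operatorname{int}U:|\mu-V(x)|<1\}.
\]
We assume that $\mathcal S$ is connected. This holds for every harmonic trap whose cloud lies inside $U$.

\begin{theorem}
(a) The density and the density matrix satisfy
\begin{equation}
L^{-d}\sum_x\big|\gamma(x,x)-\rho(\mu-V(x/L))\big|\approx0,\qquad
L^{-2d}\sum_{x,y}\big|\gamma(x,y)-\Phi(x/L)\Phi(y/L)\big|^2\approx0 .
\label{main}
\end{equation}
(b) Let $\mathcal K\subset\mathcal S$ be compact. There are $c,C,R_0$ such that, for each fixed $R\ge R_0$ and all large $L$, a single unit vector $e$ satisfies
\begin{equation}
\|b(g_Q)\psi\|\ge c,\qquad\Big\|\frac{b(g_Q)\psi}{\|b(g_Q)\psi\|}-e\Big\|\le C\ell^{-1/32}
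\label{coh}
\end{equation}
for every cube $Q\subset L\mathcal K$, where $\ell$ is the side of $Q$.
\end{theorem}

Part (a) identifies the condensate. Part (b) says that macroscopic parts of the shell become perfectly coherent as $L\to\infty$, already at fixed $R$.

\subsection{Validity on the Scale of the Hopping}

The lowest energy $E(M)$ with $M$ particles is convex in $M$. This is shown in Sect.~III~A, independently of the present section. Hence there is a $\mu_N$ such that, on the space of all particle numbers,
\[
\hH:=H-E(N)-\mu_N\Big(\sum_xn_x-N\Big)\ge0,\qquad\hH\psi=0 .
\]
The number $\mu_N$ is uniformly bounded, since it lies between $E(1)-E(0)$ and $E(|\Lambda|)-E(|\Lambda|-1)$.

\begin{lemma}\label{local}
For every $\varepsilon>0$ there is a $D$ with the following property. Let $R\ge D$, let the cell $B$ have distance at least $DR$ from $\mathbb Z^d\setminus\Lambda$, and put $u=\mu_N-V(x/L)$ for some $x\in B$. Then every unit vector with $\langle\xi,\hH\xi\rangle\le1$ obeys
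\[
\big|\,\|b(g_B)\xi\|-m(u)\big|+\|(n(g_B)-\rho(u))\xi\|\le\varepsilon .
\]
\end{lemma}

\begin{proof}
Take counterexamples with $D\to\infty$ and $u$ convergent, and translate $B$ to the origin. Note that $L/R\to\infty$. We pass to the usual classical limit of averaged spins, cf.\ Ref.~\cite{RW}. For $F\in C_c(\mathbb R^d)$, the operators $R^{-d}b(F(\cdot/R))$, $R^{-d}n(F(\cdot/R))$ and their adjoints are bounded and have commutators $O(R^{-d})$. Along a subsequence, the expectations of all polynomials $P$ in them converge to $\int P\,d\pi$. Here $\pi$ is a probability measure on the weak-$*$ compact set of fields $(\eta,\varrho)$ that obey the constraint in (\ref{MF}). It suffices to show that $|\eta|=m(u)$ and $\varrho=\rho(u)$ on the support of $\pi$.

We have $\|[(1+\hH)^{1/2},P]\|\le\|[\hH,P]\|=O(1)$, so $\langle P\xi,\hH P\xi\rangle=O(1)$. Suppose that $H'\ge0$ and that $R^{-d}(H'-\hH)$ is approximated in norm by such polynomials, with limit $\Delta$. Then $\int|P|^2\Delta\,d\pi\ge0$ for all $P$, so $\Delta\ge0$ on the support. We use this twice. In both cases continuous test functions can afterwards be replaced by measurable ones, by dominated convergence.

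First multiply $t_{xy}$ by a Hermitian kernel $\kappa(x/R,y/R)$ with $|\kappa|\le1$, equal to one outside a compact set. The resulting operator is nonnegative because $\langle\xi,H'\xi\rangle\ge\langle|\xi|,\hH|\xi|\rangle$. Choose $\kappa$ to cancel the phase of $\bar\eta(x)\eta(y)$ on a large ball. Since $J>0$, this gives $\operatorname{Re}\bar\eta(x)\eta(y)=|\eta(x)\eta(y)|$ almost everywhere. Thus $\eta$ has a constant phase, and we take $\eta\ge0$.

Next replace the state of each site $x$ by a prescribed state, independently and with a probability that is a compactly supported function of $x/R$. The dual of this channel maps $\hH$ to a nonnegative operator. Consequently no compactly supported change of $(\eta,\varrho)$ lowers $\mathcal E_u$. To first order, $(\eta,\varrho)$ must maximize $2h\eta+u\varrho$ at almost every point, where $h=J*\eta$. So either $\eta=0$, or $h>0$ and
\[
\eta=\mathcal F(h):=\frac h{\sqrt{u^2+4h^2}},\qquad h=J*\mathcal F(h).
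\]
The function $\mathcal F$ is nondecreasing, exceeds $h$ for $0<h<m(u)$, and is less than $h$ for $h>m(u)$. Hence $\sup h\le m(u)$, which settles the case $|u|\ge1$.

Let $|u|<1$. If $\inf h=0$, there are arbitrarily large balls on which $\int\eta$ is arbitrarily small. Inserting $(m(u),\rho(u))$ in such a ball gains at least $(1-|u|)^2/4-o(1)$ per unit volume, which is impossible. Thus $\inf h>0$ and $\inf h\ge\mathcal F(\inf h)$. It follows that $h=\eta=m(u)$ and $\varrho=\rho(u)$.
\end{proof}

Applying the lemma to $\psi$ and summing over cells gives $\int_U\rho(\mu_N-V)\approx\mathcal N$. Therefore $\mu_N\approx\mu$.

\section{Stable Polynomial Approach}

Lemma \ref{local} does not compare the phases of distant cells. To do so we pin the average phase of a large cube, show that all its parts follow that phase, and then remove the pin.

\subsection{Stability of the Ground State}

Let $\mathbb H$ be the open upper half plane. A polynomial is \emph{stable} if it is zero or has no zero with all variables in $\mathbb H$. We use three known facts.

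(i) Stability is preserved by products, derivatives, real shifts, real specializations, substitution of nonnegative linear forms, limits of bounded degree, and the operators $1-\partial_x\partial_y$. A nonzero stable $P$ has $\operatorname{Im}(\partial_xP/P)\le0$ on $\mathbb H^n$. If $P$ is also real, then $\partial_xP\,\partial_yP\ge P\,\partial_x\partial_yP$ at real points \cite{BB,BBL}.

(ii) If $P$ is stable with nonnegative coefficients and $P(0)=1$, its homogenization is stable \cite{BBL}. Hence $P(sf)=\prod_i(1+s\lambda_i)$ with real $\lambda_i$, for \emph{every} real vector $f$. If $f\ge0$, then $\lambda_i\ge0$.

(iii) A real polynomial in two variables that equals one at the origin and has only real zeros on every line through the origin is $\det(1+sX+s'Y)$ with real symmetric matrices $X,Y$ \cite{HV}.

Identify a state with the polynomial $\sum_T\xi(T)\prod_{x\in T}z_x$. Then $b_x=\partial_x$, and $e^{b(f)}$ shifts the variables by $f$. The semigroup $e^{-\tau H}$ preserves stability \cite{SF,Wei}, for the following reason. The potential only rescales the variables by positive numbers. The gate $\exp\tau(b_x^\dagger b_y+b_y^\dagger b_x)$ maps $(z_x+w_x)(z_y+w_y)$ to
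\[
z_xz_y+w_xw_y+(z_xw_y+z_yw_x)\cosh\tau+(z_xw_x+z_yw_y)\sinh\tau .
\]
This form has nonnegative coefficients, and its Hessian has eigenvalues $1\pm e^\tau$ and $-1\pm e^{-\tau}$. Exactly one is positive, so the form is stable \cite{COSW}. By the symbol theorem \cite{BB} the gate preserves stability, and Trotter's formula gives the claim.

Let $e_M$ be the elementary symmetric polynomial of degree $M$. It is stable, hence so is $\psi$, the normalized limit of $e^{-\tau H}e_N$. Moreover, $\sum_M\langle e_M,e^{-\tau H}e_M\rangle s^M$ has only real zeros, being the diagonal of $e^{-\tau H}\prod(1+z_x)$. Newton's inequalities and $\tau\to\infty$ show that $E(M)$ is convex. This is the argument of Ref.~\cite{Wei}.

\subsection{Pinned States}

A \emph{pin} is a function $p\ge0$ on $\Lambda$. The pinned state $\Psi=\Psi_p=e^{b(p)}\psi$ is stable with nonnegative coefficients. Let $\Pb$ and $\E$ refer to the probability $\Psi(T)^2/\|\Psi\|^2$. Test functions will always be supported in $\{p>0\}$. For these, $\Psi(T)=0$ implies $(e^{b(f)}\Psi)(T)=0$, so such $T$ can be ignored. Define the random quantities
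\begin{equation}
\varphi(f)=\frac{(b(f)\Psi)(T)}{\Psi(T)},\qquad K(f,f')=\varphi(f)\varphi(f')-\frac{(b(f)b(f')\Psi)(T)}{\Psi(T)},
\end{equation}
and write $\varphi_x=\varphi(\delta_x)$ and $K(f)=K(f,f)$. Apply (i) and (ii) to the polynomial $z\mapsto(e^{b(z)}\Psi)(T)/\Psi(T)$. For real $f$ this gives
\begin{equation}
\varphi(f)=\sum\lambda_i,\qquad K(f)=\sum\lambda_i^2\ge0,\qquad0\le K(\delta_x,\delta_y)\le\varphi_x\varphi_y .
\label{K}
\end{equation}

Suppose that $g\ge0$, $|g|_1=1$ and $p\ge\sigma g$ with $\sigma\ge1$. Then $\Psi_{p+sg}(T)>0$ for $s>-\sigma$, so the numbers $\lambda_i$ belonging to $g$ lie in $[0,1/\sigma]$. Since $(1+\lambda)^2\ge e^\lambda$ on $[0,1]$,
\begin{equation}
K(g)\le\varphi(g)/\sigma,\qquad\E e^{\varphi(g)}\le\|e^{b(g)}\|^2\le e^2 .
\label{pin}
\end{equation}

Next consider $Z(z,z')=\|\Psi\|^{-2}\sum_T(e^{b(z)}\Psi)(T)(e^{b(z')}\Psi)(T)$. The polynomial $Z(z,-z')$ is stable. Indeed, up to normalization it results from the stable polynomial $\Psi(z+y)\Psi(-z'-y')$ by applying $\prod_x(1-\partial_{y_x}\partial_{y'_x})$ and setting $y=y'=0$. Fact (ii) for $Z(\cdot,0)$ gives $\langle b(f)^2\rangle\le\langle b(f)\rangle^2$ in the state $\Psi$. Equivalently,
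\begin{equation}
\E\varphi(f)^2-(\E\varphi(f))^2\le\E K(f),\qquad\text{where }\ \E\varphi(f)^2=\|b(f)\Psi\|^2/\|\Psi\|^2 .
\label{var}
\end{equation}
A small $\E K$ gives much more than a small variance. To see this we need a variant of Sz\'asz's inequality, cf.\ Refs.~\cite{BB,Kn}.

\begin{lemma}\label{szasz}
Let $P$ be real stable with $P(0)=1$, and let all coordinates of $\zeta$ lie in a fixed compact subset of $\mathbb H$. With $\mathbf 1=(1,\dots,1)$,
\[
|\log P(\zeta)-\zeta\cdot\nabla P(0)|\le-C\,\partial_s^2\log P(s\mathbf 1)|_{s=0}.
\]
\end{lemma}

\begin{proof}
The function $h_j=-\partial_j\log P$ has nonnegative imaginary part on $\mathbb H^n$. On the diagonal it is therefore a constant plus $r_0s+\sum_ir_i/(s_i-s)$, with $r_i\ge0$ and real $s_i\ne0$. Thus $|h_j(i\tau\mathbf 1)-h_j(0)|\le\tau c_j$, where $c_j=\partial_sh_j(s\mathbf 1)|_{s=0}$. The points $\tau\zeta$ and $i\tau\mathbf 1$ are at bounded hyperbolic distance. The Schwarz-Pick lemma gives
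\[
|h_j(\tau\zeta)-h_j(i\tau\mathbf 1)|\le C\operatorname{Im}h_j(i\tau\mathbf 1)\le C\tau c_j .
\]
Integrate over $0<\tau<1$ and sum over $j$.
\end{proof}

Given $p$ and a cube $B$, define
\begin{equation}
m_B=\E\varphi(g_B),\qquad G_B=\E K(g_B)\qquad\text{in the state }\Psi_{p+g_B}.
\end{equation}
The extra pin $g_B$ makes (\ref{pin}) available. Both numbers are continuous in $p$.

\begin{lemma}\label{tail}
Let $g=0$ or $g=g_Q$ for a cube $Q$. In the state $\Psi_{p+g}$,
\[
\Pb\big(\varphi(g_B)\le m_B/2\big)\le Ce^{-cm_B^2/G_B},\qquad\E\min\{1,K(g_B)\}\le CG_B .
\]
\end{lemma}

\begin{proof}
Let $s>0$, let $\zeta$ be $e^{2\pi i/3}$ or $i$, and put $z=s\zeta g_B+(1+i)g$. Form $Z$ with $\Psi'=\Psi_{p+g_B}$. Apply Lemma \ref{szasz} to $Z(y_1sg_B+y_2g,-y_3sg_B-y_4g)$ at $y=(\zeta,1+i,-\bar\zeta,-1+i)$. In the state $\Psi'$ we have $Z(\tau f,-\tau f)=1-\tau^2\E K(f)+O(\tau^3)$ and $\E K(sg_B+g)\le2s^2G_B+2$. Hence
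\begin{equation}
\|e^{b(z)}\Psi'\|^2\le C\|\Psi'\|^2\exp(2sm_B\operatorname{Re}\zeta+Cs^2G_B).
\label{gauss}
\end{equation}
By stability, replacing $1+i$ by $1$ in $z$ cannot increase the modulus of any coefficient of $e^{b(z)}\Psi'$. After this replacement the coefficient is $\Psi_{p+g}(T)\prod_i(1+\lambda_i+s\zeta\lambda_i)$, where the $\lambda_i\ge0$ belong to $g_B$ in the state $\Psi_{p+g}$. Also $\|\Psi'\|\le e\|\Psi_p\|\le e\|\Psi_{p+g}\|$. With $\lambda_i'=\lambda_i/(1+\lambda_i)$, we obtain in the state $\Psi_{p+g}$
\[
\E\prod_i|1+s\zeta\lambda_i'|^2\le C\exp(2sm_B\operatorname{Re}\zeta+Cs^2G_B).
\]
For $\zeta=e^{2\pi i/3}$ the product is at least $e^{-s\varphi(g_B)}$, since $1-x+x^2\ge e^{-x}$ for $x\ge0$. Markov's inequality with $s=m_B/(4CG_B)$ gives the first claim. For $\zeta=i$ the product is at least $s^2\min\{1,K(g_B)\}/4$, and $s^2=1/G_B$ gives the second.
\end{proof}

The dynamics enters through a gradient bound on $K$. For real $f$ and sites with $\varphi_x>0$, put
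\begin{equation}
w_x=K(f,\delta_x)/\varphi_x,\qquad\mathcal D=\sum_{x,y}t_{xy}\varphi_x\varphi_y(w_x-w_y)^2 ,
\end{equation}
where the sum is over such sites in the support of the pin.

\begin{lemma}\label{dir}
Let $|q|_2\le1$ and $|f|_1\le2$. In the state $\Psi=\Psi_q$,
\[
\langle\Psi,\hH\Psi\rangle\le C|q|_2^2\|\Psi\|^2,\qquad\E\frac{\mathcal D}{1+\varphi(|f|)^2}\le C(|q|_2^2+|f|_2^2).
\]
\end{lemma}

\begin{proof}
Let $z$ be complex with $|z_x|\le3$. Polar decomposition at each site gives $e^{b(z)}=e^{iA'}e^A$, where $A$ and $A'$ are sums of Hermitian one-site terms of norm at most $C|z_x|$. For $X=A$ and $X=iA'$, expanding each term of $\hH$ to second order gives
\begin{equation}
\|e^X\hH e^{-X}+e^{-X}\hH e^X-2\hH\|\le C|z|_2^2 .
\label{dc}
\end{equation}
For $X=A$, the first two terms have zero expectation in $e^A\psi$ because $\hH\psi=0$. So this state, once normalized, has energy at most $C|z|_2^2$. For $X=iA'$ both terms are nonnegative, so $e^{-iA'}\hH e^{iA'}\le2\hH+C|z|_2^2$. Thus
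\[
\|\hH^{1/2}e^{b(z)}\psi\|\le C|z|_2\|e^{b(z)}\psi\| .
\]
The choice $z=q$ is the first claim. Cauchy's formula for $z=q+\zeta f$, $|\zeta|=1$, shows that $v=b(f)\Psi$ satisfies $\|\hH^{1/2}v\|\le C(|q|_2+|f|_2)\|\Psi\|$.

Let $\chi>0$ be the sum of the ground states for all particle numbers. For $x,y\notin T$ put $s=(\chi(T+x)/\chi(T+y))^{1/2}$ and $\delta\xi=s\,\xi(T+y)-s^{-1}\xi(T+x)$. The ground state representation in each sector gives, for real $\xi$,
\[
\sum_T\sum_{x,y\notin T}t_{xy}(\delta\xi)^2\le2\langle\xi,\hH\xi\rangle .
\]
The ratio $F_x=v(T+x)/\Psi(T+x)$ equals $\varphi(f)-w_x$, and $|F_x|\le\varphi(|f|)$ by (\ref{K}). Direct multiplication yields
\[
\Psi(T+x)\Psi(T+y)(F_x-F_y)^2=(\delta v-F_x\delta\Psi)(\delta v-F_y\delta\Psi)\le\big(1+\varphi(|f|)^2\big)\big((\delta v)^2+(\delta\Psi)^2\big).
\]
Divide by $1+\varphi(|f|)^2$, multiply by $t_{xy}$, and sum.
\end{proof}

\subsection{Induction over Length Scales}

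Lemma \ref{dir} controls $K$ where $\varphi$ is not small, and Lemma \ref{tail} shows that $\varphi$ is rarely small when $K$ is controlled. We now close this circle.

Fix a compact set $\mathcal K'\subset\mathcal S$, on which the constants may depend. All cubes will lie in $L\mathcal K'$. We take $R$ large and then $L$ large. By Lemma \ref{local} and $\mu_N\approx\mu$, there is an $m_0>0$ such that
\begin{equation}
\|b(g_B)\xi\|^2\ge2m_0^2\quad\text{for all cells $B$ and unit vectors with }\langle\xi,\hH\xi\rangle\le1 .
\label{m0}
\end{equation}
Choose exponents
\[
\max\{\alpha,\tfrac12\}<\beta<d-1,\qquad1<\theta<\beta/\alpha,\qquad a=\min\{\tfrac1{32},\tfrac12(d-1-\beta)\}.
\]
Below, $o(1)$ tends to zero as the side $\ell$ tends to infinity, uniformly in everything else. Since $\ell\ge R$, it is small for all cubes.

\begin{lemma}\label{ind}
Let $\Omega$ be a cube of side $\ell_\Omega$ and put $\sigma=\ell_\Omega^a$. Suppose that $p\ge\sigma g_\Omega$ and $|p|_2\le2^{d+2}\ell_\Omega^{a-d/2}$. Then every cube $Q\subset\Omega$ of size $k$ satisfies
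\begin{equation}
G_Q\le R^{-1}k^{-\beta}+\sigma^{-1/4}.
\label{hyp}
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{pin}) we always have $G_\Omega\le1/\sigma$. In the first three steps we allow $|p|_2$ to be twice as large as stated. We assume (\ref{hyp}) for all $Q\subset\Omega$ with an extra factor $3$ on the right, and deduce it without that factor.

\emph{Step 1: small values of $\varphi$ are rare.} By Lemma \ref{dir}, the normalized states $\Psi_{p+g_B}$ have energy at most $CR^{2a-d}\le1$. Equations (\ref{var}) and (\ref{m0}) therefore give $m_B\ge m_0$ for cells. By Lemma \ref{tail}, each cell has $\varphi(g_B)\ge m_0/2$ with probability at least $1/2$, in every state $\Psi_{p+g_Q}$. Averaging over the cells of $Q$ gives $m_Q\ge m_0/4$ for all $Q\subset\Omega$. Put $c_0=m_0/8$.

Given a side $\ell=kR\le\ell_\Omega$, let $r$ be the smallest size with $Rr^\beta\ge\log^\theta\ell$. Then $r\le k$ and $r^\alpha=o(\log\ell)$. Call the cubes of size $r$ \emph{blocks}. In each state covered by Lemma \ref{tail}, every block $B\subset\Omega$ obeys
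\begin{equation}
\Pb(\varphi(g_B)<c_0)\le C\exp(-c\log^\theta\ell).
\label{rare}
\end{equation}
This decays faster than any power of $\ell$.

\emph{Step 2: oscillation of $w$.} Put $W_B=K(f,g_B)/\varphi(g_B)$. This is the average of $w_x$ over the block $B$ with weights $\varphi_x$. Consider a cube $Q'$ of size $j$ in which every block has $\varphi(g_B)\ge c_0$. By (\ref{J}), $t_{xy}\ge R^{-d}\ell^{-o(1)}$ between adjacent blocks. Jensen's inequality then gives
\[
\sum_{B\sim B'}(W_B-W_{B'})^2\le\ell^{o(1)}R^d|B|^{-2}\mathcal D\le\ell^{o(1)}\mathcal D/|B| .
\]
Let $\bar W_{Q'}$ be the unweighted average of the $W_B$. The discrete Poincar\'e inequality yields
\begin{equation}
\avg_{B\subset Q'}(W_B-\bar W_{Q'})^2\le\ell^{o(1)}j^{2-d}R^{-d}\mathcal D .
\label{osc}
\end{equation}
The same holds for the union of two cubes of size $j$ with a common face.

\emph{Step 3: improvement.} Let $Q\subset\Omega$ have side $\ell=kR$. Let $Q^*\subset\Omega$ be the smallest cube containing $Q$ with side at least $\ell^{16d/a}$, or $Q^*=\Omega$ if there is none. The assumed bound and $G_\Omega\le1/\sigma$ imply
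\[
G_{Q^*}^{1/2}\le C\ell^{-2d}+\sigma^{-1/2}.
\]
We work in $\Psi_{p+g_Q}$ with $f=g_Q$, so that $W_B\ge0$. Put $M=\log^2\ell$. Let $\mathcal G$ be the event that $\varphi(g_Q)\le M$, that $K(g_{Q^*})\le1$, and that $\varphi(g_B)\ge c_0$ for all blocks in $Q^*$. There are only polynomially many such blocks. So (\ref{pin}), (\ref{rare}) and Lemma \ref{tail} give $\Pb(\mathcal G^c)\le CG_{Q^*}+\ell^{-2d}$. Since $K(g_Q)\le\varphi(g_Q)$,
\[
\E K(g_Q)1_{\mathcal G^c}\le CG_{Q^*}^{1/2}+\ell^{-d}.
\]

On $\mathcal G$ we write
\begin{equation}
K(g_Q)=\varphi(g_Q)\bar W_{Q^*}+\avg_{B\subset Q}\varphi(g_B)(W_B-\bar W_{Q^*}).
\label{split}
\end{equation}
The form $K$ is positive semidefinite, so $c_0\bar W_{Q^*}\le K(g_Q,g_{Q^*})\le MK(g_{Q^*})^{1/2}$. By Lemma \ref{tail}, the first term of (\ref{split}) contributes at most $CM^2G_{Q^*}^{1/2}$ to the expectation.

For the second term, apply (\ref{osc}) to the $O(\log\ell)$ nested cubes from $Q$ to $Q^*$. The averages $\bar W$ of two consecutive cubes differ by at most $2^{d/2}$ times the root mean square oscillation in the larger one. Because $d\ge2$, the factor $j^{2-d}$ does not grow along the chain. Hence
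\[
\avg_{B\subset Q}(W_B-\bar W_{Q^*})^2\le\ell^{o(1)}k^{2-d}R^{-d}\mathcal D .
\]
We have $\E\varphi(g_B)^2\le1$, and Lemma \ref{dir} gives $\E\mathcal D1_{\mathcal G}\le CM^2\ell^{2a-d}$. The Cauchy-Schwarz inequality now leads to
\begin{equation}
G_Q\le\ell^{a+o(1)}k^{1-d}R^{-d}+C(\ell^{-2d}+\sigma^{-1/2})\log^4\ell+\ell^{-d}.
\end{equation}
Since $2a\le d-1-\beta$ and $2a<d-1$, this implies (\ref{hyp}) when $R$ is large.

\emph{Step 4: induction.} If $\Omega$ is a cell, $G_\Omega\le1/\sigma$ proves the lemma. For a larger cube consider $p_s=p+s2^d\sigma g_\Omega$, $0\le s\le1$. Its norm is at most $\frac54\,2^{d+2}\ell_\Omega^{a-d/2}$. As $2^{d/2-a}>\frac54$, the pin $p_1$ meets the assumptions of the lemma for each of the $2^d$ cubes of side $\ell_\Omega/2$ in $\Omega$. By induction, (\ref{hyp}) holds at $s=1$ up to a factor $2^{a/4}<3$. The largest ratio of the two sides of (\ref{hyp}) is continuous in $s$. By Steps 1--3 it never lies in $(1,3]$. It is therefore at most one at $s=0$.
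\end{proof}

\subsection{Removal of the Pin}

A pin of strength $\sigma$ would align even two independent condensates, to an accuracy of order $\sigma^{-1/2}$. A much better alignment, however, must already be present in $\psi$.

\begin{lemma}\label{unpin}
Let $f$ be real with $|f|\le p$ and $|f|_1\le2\le|p|_1$. If $\|b(f)\Psi_p\|\le\delta\|\Psi_p\|$ with $\delta$ below a small absolute constant, then
\[
\|b(f)\psi\|^2\le C|p|_1^2\,\delta^{1/2}.
\]
\end{lemma}

\begin{proof}
For $q=p$ and $q=p+f$ put $P(z)=\langle e^{b(q)}\psi,e^{b(z)}\psi\rangle$. This is a real specialization of $Z$ for the state $\psi$, so it is stable, and its coefficients are nonnegative. Since $\psi$ has a fixed particle number, $P(0)=1$ and the linear part of $P$ is $\langle b(q)\psi,b(z)\psi\rangle$. By (ii) and (iii),
\[
P(sp+s'f)=\det(1+sX+s'Y).
\]
Take $X$ diagonal. Its entries $X_i$ are nonnegative because $P(sp)>0$ for $s\ge0$. The linear terms give $\sum X_i\le2|p|_1^2$ and $\operatorname{tr}Y=\langle b(q)\psi,b(f)\psi\rangle$.

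On the other hand $P(p+s'f)=\langle e^{b(q-p)}\Psi_p,e^{s'b(f)}\Psi_p\rangle$. After division by $\|\Psi_p\|^2$, its value at $s'=0$ is $1+O(\delta)$ and its first two derivatives there are $O(\delta)$. Differentiating the logarithm of the determinant therefore gives
\[
\Big|\sum_i\frac{Y_{ii}}{1+X_i}\Big|\le C\delta,\qquad\sum_{i,j}\frac{Y_{ij}^2}{(1+X_i)(1+X_j)}\le C\delta .
\]
The second bound implies $|Y_{ii}|/(1+X_i)\le C\delta^{1/2}$. Consequently
\[
|\operatorname{tr}Y|\le C\delta+\sum_i\frac{X_i|Y_{ii}|}{1+X_i}\le C|p|_1^2\delta^{1/2}.
\]
The difference of the traces for the two choices of $q$ is $\|b(f)\psi\|^2$.
\end{proof}

Let $Q_1,Q_2$ be cubes of side $\ell=kR$ with a common face. Put
\[
g=\tfrac12(g_{Q_1}+g_{Q_2}),\qquad\sigma=\ell^a,\qquad p=2\sigma g .
\]
Lemma \ref{ind}, and with it (\ref{rare}), applies to both cubes. In the state $\Psi_p$, let $\mathcal G$ be the event that $\varphi(g)\le\log^2\ell$ and that all blocks in $Q_1\cup Q_2$ have $\varphi(g_B)\ge c_0$. Then $\Pb(\mathcal G^c)\le\ell^{-2d}$, and $m_i:=\E\varphi(g_{Q_i})$ lies in $[c_0/2,1]$. Choose
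\[
f=m_2g_{Q_1}-m_1g_{Q_2}.
\]
Then $|f|\le2g$ and $\E\varphi(f)=0$. By (\ref{var}), $\E\varphi(f)^2\le\E K(f)$.

The average of the $W_B$ with weights $\varphi(g_B)$ is $W^*=K(f,g)/\varphi(g)$. Let $\bar W$ be the unweighted average. Since $\varphi(g)|W^*-\bar W|\le\avg_B\varphi(g_B)|W_B-\bar W|$, we have on $\mathcal G$
\[
K(f)\le|\varphi(f)W^*|+4\avg_B\varphi(g_B)|W_B-\bar W| .
\]
By (\ref{pin}), $(W^*)^2\le K(f)K(g)/\varphi(g)^2\le K(f)/(2\sigma c_0)\le K(f)/4$. So the first term contributes at most $\frac12\E K(f)$ to the expectation. By (\ref{osc}) and Lemma \ref{dir}, the second contributes at most $\ell^{a+o(1)}k^{1-d}R^{-d}$. On $\mathcal G^c$ we use $K(f)\le4\varphi(g)^2$ and (\ref{pin}), which give a contribution $C\ell^{-d}$. Altogether
\[
\|b(f)\Psi_p\|^2/\|\Psi_p\|^2\le\E K(f)\le\ell^{1-d+a+o(1)}\le\ell^{-1/2}.
\]
Lemma \ref{unpin} with $\delta=\ell^{-1/4}$ gives $\|b(f)\psi\|^2\le C\ell^{2a-1/8}$. In terms of $v_Q=b(g_Q)\psi$, we have proved for the unpinned ground state that
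\begin{equation}
\|m_2v_{Q_1}-m_1v_{Q_2}\|\le C\ell^{-1/32},\qquad m_1,m_2\in[c_0/2,1].
\label{align}
\end{equation}

\subsection{The Condensate in the Trap}

We now prove the theorem. By (\ref{m0}), $\|v_B\|\ge m_0$ for cells. Suppose that $\|v_Q\|\ge m_0/2$ for all cubes of side $\ell$. By (\ref{align}), the directions of $v_Q$ for adjacent cubes differ by at most $C\ell^{-1/32}$. The vector of a cube of side $2\ell$ is the average of the vectors of its $2^d$ parts. Its direction is thus within $C\ell^{-1/32}$ of theirs, and its norm is at least $1-C\ell^{-1/32}$ times their smallest norm. The sum of these errors over $\ell=R,2R,4R,\dots$ is at most $CR^{-1/32}$. For large $R$ the bound $\|v_Q\|\ge m_0/2$ therefore persists on all scales. Moreover, the direction for a cube of side $\ell$ is within $C\ell^{-1/32}$ of that for any cube containing it.

Because $\mathcal S$ is open and connected, we can choose $\mathcal K'$ so that $L\mathcal K$ is covered by a bounded number of cubes in $L\mathcal K'$, connected through faces, with a common side comparable to $L$. By (\ref{align}) their directions agree up to $CL^{-1/32}$. Taking $e$ to be one of these directions proves (\ref{coh}) for cubes up to this side. Larger cubes follow by averaging. This is part (b).

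For part (a), let $\mathcal K$ consist of the points with $\Phi\ge\varepsilon$ and distance at least $\varepsilon$ from $\partial U$. Part (b) and Lemma \ref{local} give $\langle v_B,v_{B'}\rangle\approx\Phi(x/L)\Phi(y/L)$, uniformly for cells $B\ni x$ and $B'\ni y$ in $L\mathcal K$. Apart from a fraction $O(\varepsilon)$ near the boundary, all other cells have $\|v_B\|$ and $\Phi$ of order $\varepsilon$ in the limit. Letting $\varepsilon\to0$ proves the second relation in (\ref{main}) with $\gamma$ averaged over cells. The first, averaged over cells, is Lemma \ref{local}.

It remains to remove the cell averages. The exchange of two sites is $S_{xx'}=(1+\vec\sigma_x\cdot\vec\sigma_{x'})/2$ in terms of Pauli matrices. Hence, away from the boundary,
\[
\avg_{x,x'\in B}\|(1-S_{xx'})\psi\|^2=1-4\|v_B\|^2-\|(2n(g_B)-1)\psi\|^2+O(R^{-d})\approx0,
\]
by Lemma \ref{local} and $4m^2+(2\rho-1)^2=1$. For $y\ne x,x'$, both $|\gamma(x,y)-\gamma(x',y)|$ and $|\gamma(x,x)-\gamma(x',x')|$ are at most $2\|(1-S_{xx'})\psi\|$. Thus $\gamma$ and its diagonal are close to their cell averages in mean square. This completes the proof of the theorem.

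Equation (\ref{main}) is a bound in the Hilbert-Schmidt norm. The two largest eigenvalues $N_0\ge N_1$ of $\gamma$ and the momentum distribution therefore satisfy
\begin{equation}
\frac{N_0}{L^d}\approx\mathcal N_0:=\int_U\Phi^2,\qquad\frac{N_1}{L^d}\approx0,\qquad
\frac1{L^{2d}}\sum_{x,y}e^{ik\cdot(x-y)/L}\gamma(x,y)\approx\Big|\int_Ue^{ik\cdot x}\Phi(x)\,dx\Big|^2 .
\end{equation}
In particular, $\liminf_{L\to\infty}N_0/N>0$ for every sufficiently large fixed $R$.

For the isotropic trap $V=|x|^2$ in $d=3$, with the cloud inside $U$, the integrals are elementary:
\begin{align}
\mathcal N&=\frac{4\pi}{15}\big[(\mu+1)^{5/2}-(\mu-1)_+^{5/2}\big],\\
\mathcal N_0&=\frac{4\pi}{15}\big[(\mu+1)^{5/2}+(\mu-1)_+^{5/2}\big]-\frac{8\pi}{105}\big[(\mu+1)^{7/2}-(\mu-1)_+^{7/2}\big].
\end{align}
As $\mu\to-1$, the condensate fraction $\mathcal N_0/\mathcal N$ tends to one and $\Phi^2$ becomes the parabola of Gross-Pitaevskii theory. For $\mu>0$ the maximum of $\Phi$ lies on the half-filled sphere $|x|^2=\mu$. For $\mu>1$ the profile vanishes in the filled core $|x|^2\le\mu-1$. For large $\mu$ the condensate fraction is asymptotic to $1/(2\mu)$. The condensate is then a thin shell of radius $\sqrt\mu$, and the normalized momentum peak approaches $\sin^2(\sqrt\mu|k|)/(\mu|k|^2)$. Its width decreases as $\mu^{-1/2}$.

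\section{Conclusions}

A dense trapped hard-core gas has a single coherent condensate in its exact ground state, when the hopping range is large and fixed. The three qualitative predictions of Ref.~\cite{ZS} hold in this setting with all quantum fluctuations included: the maximum at half filling, the depletion of the center and the narrowing of the momentum peak. The mean-field profile was known. What is new is the proof that it is the condensate wave function in a trap arbitrarily larger than the hopping range.

The profile is determined only up to an error that vanishes as $R\to\infty$, and we have no numerical value for $R_0$. The large range provides the local order from which the induction starts. The tail in (\ref{J}) carries the gradient estimate across rare regions where $\varphi$ is small. Nearest-neighbor hopping would need a substitute for both. Positive temperature would need a substitute for the ground state estimates in Lemmas \ref{local} and \ref{dir}.

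\end{document}
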